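\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Regularity and loss of convexity for small crystals]{Regularity and loss of convexity for small crystals with arbitrary surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Equilibrium crystals of small mass in a Lipschitz potential are shown to be Lipschitz domains, for every surface tension and in every dimension, with a sharp pointwise bound on the oscillation of the boundary relative to the Wulff shape. In three dimensions, convexity can fail at arbitrarily small masses, even for a $C^1$ norm and a smooth, radially increasing potential.
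\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Wulff problem and small crystals}
Let $n\ge2$. A \emph{surface tension} is a convex, positively $1$-homogeneous function $f:\R^n\to[0,\infty)$ that vanishes only at the origin. It is the support function of a convex body $K$, the \emph{Wulff shape}, whose gauge we denote by $f_*$. The surface energy of a set of finite perimeter is
\[
\Phi(E)=\int_{\pa^*E}f(\nu_E)\,d\Hn ,
\]
and the Wulff inequality reads $\Phi(E)\ge n|K|^{1/n}|E|^{1-1/n}$, with equality for homothetic copies of $K$. Translating $K$ does not change $\Phi$, so we place the barycenter of $K$ at the origin.

Figalli, Maggi, and Pratelli \cite{FMP} proved that
\begin{equation}\label{FMP}
\min_{y\in\R^n}|E\Delta(K+y)|^2\le C(n)\,|K|\,\big(\Phi(E)-\Phi(K)\big)\qquad\text{if }|E|=|K| .
\end{equation}
Following the isotropic result of Fusco and Julin \cite{FJ}, Neumayer \cite{Neu} showed that the deficit also controls the orientation of the boundary. Her \emph{oscillation index} measures the integral over $\pa^*E$ of the nonnegative quantity
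\begin{equation}\label{osc}
f(\nu_E(x))-\nu_E(x)\cdot\frac{x-y}{f_*(x-y)},
\end{equation}
for a suitable center $y$. She obtained the sharp exponent for elliptic surface tensions and for planar crystalline ones, and DeMason \cite{DeM} treated crystalline ones in all dimensions. These proofs rely on knowing the structure of almost minimizers near $K$. For a general $f$, the only regularity available in \cite{Neu} is a pair of density estimates.

The same division appears in the problem that motivates much of this theory. A crystal of mass $m$ in a Borel potential $g\ge0$ is a solution of
\begin{equation}\label{problem}
\min\Big\{\En(E)=\Phi(E)+\int_Eg\,dx\ :\ |E|=m\Big\}.
\end{equation}
Figalli and Maggi \cite{FM} showed that, for a coercive and locally bounded $g$, minimizers of small mass are connected and uniformly close to a Wulff shape. They are moreover convex in each of three cases:
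\begin{enumerate}
\item $n=2$ \cite{FM};
\item $f$ is of class $C^{2,\alpha}$ and elliptic, and $g\in C^1$ \cite{FM};
\item $K$ is a polytope, by a theorem of Figalli and Zhang \cite{FZ}.
\end{enumerate}
None of these results requires convexity of $g$. In the plane there is also a Lipschitz regularity theory for general anisotropies \cite{ANP}.

Cases (2) and (3) lie at opposite ends of the range of surface tensions, and they leave two questions open when $n\ge3$. Does a small crystal with an arbitrary surface tension have any regularity beyond density estimates? Is it always convex? The second question is related to one of Almgren, recorded in \cite[p.~146]{FM}: are minimizers convex if $g$ is convex or, more generally, has convex sublevel sets? For work on that question, see \cite{McC,CC,DPG,Ind}.

\subsection{Statements of the main theorems}
We answer the first question positively and the second negatively. Let $M_\Phi=\max_{S^{n-1}}f$.

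\begin{theorem}\label{thm:lip}
There are constants $c,C>0$, depending only on $n$, with the following property. Let $f$ be any surface tension. Suppose that $\inf g=0$ and that $\min\{g,1\}$ is $L$-Lipschitz. Let $E$ be a minimizer of \eqref{problem} with $m=|rK|$, and set
\[
\e=r^2M_\Phi L .
\]
If $\e\le c\min\{1,r\}$, then there is $x_0\in\R^n$ such that
\begin{enumerate}
\item[(i)] $x_0+(1-C\e)rK\subset E\subset x_0+(1+C\e)rK$;
\item[(ii)] $E$ is star-shaped with respect to every point of $x_0+(1-C\e)rK$, so that $\pa E$ is a Lipschitz radial graph over the sphere;
\item[(iii)] for $\Hn$-a.e.\ $x\in\pa E$,
\[
0\le f(\nu_E(x))-\nu_E(x)\cdot\frac{x-x_0}{f_*(x-x_0)}\le 2C\e\,f(\nu_E(x)).
\]
\end{enumerate}
\end{theorem}

If $g$ is locally Lipschitz and coercive, the theorem applies to $g-\min g$ at all small masses. No smoothness, ellipticity, or symmetry of $f$ is assumed. Part (iii) bounds the oscillation \eqref{osc} pointwise rather than on average. In particular, when $\pa K$ is $C^1$, the normals of $E$ converge uniformly to those of $K$ as $m\to0$. The linear dependence on $\e$ is optimal in both (i) and (iii); see Example~\ref{ex:box}.

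The inclusion (i) does not need continuity of the potential.

\begin{definition}
A set $E$ with $|E|=|K|$ is an \emph{$\e$-minimizer} of $\Phi$ if $\Phi(E)\le\Phi(G)+\e|E\Delta G|$ whenever $|G|=|E|$.
\end{definition}

\begin{theorem}\label{thm:haus}
There are constants $c,C>0$, depending only on $n$, such that for every surface tension, every $\e$-minimizer $E$ with $\e\le c$ satisfies
\[
x_0+(1-C\e)K\subset E\subset x_0+(1+C\e)K\qquad\text{for some }x_0\in\R^n .
\]
\end{theorem}

The corresponding estimate in \cite{FM} has $\e^{1/n}$ in place of $\e$.

To state the result on convexity, let $\mathcal K$ be the space of origin-symmetric convex bodies in $\R^3$, with the Hausdorff distance. Let $\mathcal G$ be the set of $g\in C^\infty(\R^3)$ that are nondecreasing functions of $|x|$, vanish to infinite order at the origin, and satisfy $g(x)\ge|x|-1$. We give $\mathcal G$ the topology of locally uniform convergence of all derivatives. Both spaces are completely metrizable.

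\begin{theorem}\label{thm:nonconvex}
For every pair $(K,g)$ in a dense $G_\delta$ subset of $\mathcal K\times\mathcal G$, there are masses $m_j\to0$ such that no minimizer of \eqref{problem} with mass $m_j$ is convex.

In particular, this happens for some pairs in which $g$ is a smooth, strictly increasing function of $|x|$, and $K$ is a strictly convex $C^1$ body arbitrarily close to the unit ball.
\end{theorem}

Thus the convexity found in cases (1)--(3) does not extend to all surface tensions. The form of Almgren's question that concerns convex sublevel sets also has a negative answer, even in the small mass regime and even when the sublevel sets are concentric balls. For such potentials the isotropic minimizers are balls, and planar minimizers are convex for every $f$ and every mass \cite{Ind}.

We do not treat Almgren's question for convex potentials. We also do not know whether (ii) holds for all $\e$-minimizers.

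\subsection{Discussion of the proofs}
There is no local regularity theory for a general $f$. We therefore approximate $f$ by smooth elliptic surface tensions and prove a global estimate that does not depend on their ellipticity. After rescaling to $r=1$, we consider the sets
\[
N_t=\{\zeta\in K:\ (1-t)E+t\zeta\subset E\},\qquad 0<t\le\tfrac12 .
\]
Let $1-\eta(t)$ be the radius of the largest Wulff shape contained in $N_t$. We show that $\eta(t)$ cannot lie between $C\e$ and a dimensional constant. Since $\eta$ is continuous and $\eta(1/2)$ is small, it follows that $\eta(t)\le C\e$ for all $t$, which is (ii).

To obtain this gap, we slide a slightly smaller Wulff shape inside $N_t$. Each contact produces two points of $\pa E$ with the same normal. Because $g$ is Lipschitz, their anisotropic mean curvatures differ by only $O(t\e)$, and this forces both points to have almost the curvatures of $K$. A Jacobian estimate then shows that the contact normals fill a definite portion of the sphere. However, $E$ has hardly more surface energy than is needed for its Gauss map to cover the sphere once. So the two points usually lie on the same supporting hyperplane of $E$, and this bounds $\eta$.

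Two-point comparisons go back to Korevaar \cite{Kor}, and were applied to \eqref{problem} by De Philippis and Goldman \cite{DPG}. Comparison with a homothetic copy was used by Clarke \cite{Cla} to prove Lipschitz bounds for convex variational integrals. The Jacobian estimate is of Alexandrov--Bakelman--Pucci type, as in \cite{Sav}.

Theorem~\ref{thm:nonconvex} starts from an observation in \cite{FZ}: moving the facets of a polytope may split a vertex. We arrange that the crystal associated with a polytope $K$ has a short edge where $K$ has only a vertex. We then replace $K$ by $K+\delta B$, where $B$ is the unit ball and $\delta$ is extremely small. This rounds the edge, but nothing makes the rounding uniform along it. In a convex minimizer its radius would be asymptotic to $\delta/(\mu-g)$, where $\mu$ is the Lagrange multiplier. Hence $1/(\mu-g)$ would be convex along the edge, and we choose $g$ so that it is not. A Baire category argument repeats this at a sequence of scales.

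Section~\ref{sec:prelim} collects the background. Section~\ref{sec:smooth} contains the main estimate, and Section~\ref{sec:general} deduces Theorems~\ref{thm:lip} and~\ref{thm:haus} from it. Theorem~\ref{thm:nonconvex} is proved in Section~\ref{sec:nonconvex}.

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{Mag} for sets of finite perimeter and to \cite{Sch} for convex bodies. Sets that differ by a null set are identified.

\subsection{Convex bodies and the surface energy}
An invertible linear map, applied to $E$, $K$, and $g$ simultaneously, multiplies $\Phi(E)$, $|E|$, and $\int_Eg$ by the same factor. Since $K$ is centered, we have $-K\subset nK$. By John's theorem we may therefore arrange that
\begin{equation}\label{round}
B_{1/R}\subset K\subset B_R,\qquad R=R(n).
\end{equation}
In Sections~\ref{sec:prelim}--\ref{sec:general}, the constants $c,C$ depend only on $n$ and $R$.

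For a compact set $Z$, let $h_Z(\nu)=\max_{x\in Z}x\cdot\nu$, and let $\rho(Z)$ be the largest $s\ge0$ such that $Z$ contains a translate of $sK$. We put $\rho(\emptyset)=0$. If $Z$ is a convex body with surface area measure $S_Z$, then
\begin{equation}\label{inradius}
\Phi(Z)=\int f\,dS_Z,\qquad n|Z|=\int h_Z\,dS_Z,\qquad |Z|\le\rho(Z)\,\Phi(Z).
\end{equation}
For the last inequality, apply the coarea formula to $d(x)=\max\{s:x+sK\subset Z\}$. This function satisfies $f(-\nabla d)=1$ a.e., and its superlevel sets are convex subsets of $Z$, so their surface energy is at most $\Phi(Z)$.

We will use Tietze's theorem \cite[Theorem 4.10]{Val}: a connected open set is convex if, near each of its boundary points, it lies on one side of a hyperplane through that point.

We also recall the usual calibration inequality. Let $D$ be a smooth domain, and let $X$ be a $C^1$ vector field with values in $K$ such that $X\cdot\nu_D=f(\nu_D)$ on $\pa D$. By the divergence theorem,
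\begin{equation}\label{calib}
\Phi(E\cap D)\le\Phi(E)-\int_{E\setminus D}\DIV X,\qquad
\Phi(E\cup D)\le\Phi(E)+\int_{D\setminus E}\DIV X .
\end{equation}
The operation may be confined to an open set that compactly contains the piece being removed or added. In particular, intersection with a half-space does not increase $\Phi$.

\subsection{Properties of minimizers}
The next lemma is a version of the density estimates in \cite{FM,Neu}.

\begin{lemma}\label{lem:density}
Assume \eqref{round}. Let $\Omega\supset2K$ be closed and convex, and let $g\ge0$ satisfy $g\le1$ on $2K$. Suppose that $E$ minimizes $\En$ among subsets of $\Omega$ of volume $|K|$, and that $|E\Delta K|\le\sigma\le c$. Then $E$ has a compact representative with $|\pa E|=0$, and
\[
(1-C\sigma^{1/n})K\subset E\subset(1+C\sigma^{1/n})K .
\]
\end{lemma}

\begin{proof}
Excess volume can be removed by cutting with a half-space, without increasing $\En$. Hence, for every ball $B'\subset2K$,
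\[
\Phi(E)\le\Phi(E\cup B')+|B'\setminus E| .
\]
Put $v(s)=|B_s(x)\setminus E|$. The isoperimetric inequality gives $v^{1-1/n}\le Cv'+Cv$ for a.e.\ small $s$. It follows that $v(s)\ge cs^n$ for $s\le c$, at each point $x\in\frac32K$ in the measure-theoretic support of $\R^n\setminus E$. Since $|K\setminus E|\le\sigma$, the first inclusion follows.

Now let $B'$ be disjoint from $\frac12K$, and put $G=E\setminus B'$. Choose $s\in[\frac12,1]$ with $|G\cup sK|=|K|$. The Wulff inequality gives $\Phi(G\cap sK)\ge\frac ns|G\cap sK|$, while $\Phi(sK)=\frac ns|sK|$. By submodularity,
\[
\Phi(G\cup sK)\le\Phi(G)+2n|sK\setminus G| .
\]
Minimality therefore gives $\Phi(E)\le\Phi(E\setminus B')+(2n+1)|E\cap B'|$. As before, $|E\cap B_s(x)|\ge cs^n$ for $s\le c$, at points of the support of $E$ outside $\frac34K$. This gives the second inclusion. By the Lebesgue density theorem, the supports of $E$ and of its complement meet in a null set.
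\end{proof}

From now on, minimizers are represented by their supports. Suppose that $g\in C^1$ and that $E$ is a bounded minimizer, compactly contained in $\Omega$ if there is such a constraint. Define
\begin{equation}\label{mu}
\mu=\frac1{n|E|}\Big((n-1)\Phi(E)+\int_{\pa^*E}g\;x\cdot\nu_E\,d\Hn\Big).
\end{equation}
Let $E_\tau$ be sets in a small neighborhood of $E$ with $|E_\tau\Delta E|\to0$ and $\Phi(E_\tau)\to\Phi(E)$ as $\tau\to0$. Restoring their volume by a dilation and using minimality, we obtain
\begin{equation}\label{lagrange}
\En(E_\tau)-\En(E)\ge\mu\big(|E_\tau|-|E|\big)-o(|E_\tau\Delta E|).
\end{equation}
This requires no differentiability of $f$.

\subsection{Elliptic surface tensions}
We call $f$ \emph{smooth and elliptic} if $\pa K$ is $C^\infty$ with positive curvature. Then $\nabla f:S^{n-1}\to\pa K$ is the inverse of the Gauss map. Its differential $a(\nu)$ is a positive definite operator on $\nu^\perp$, and $dS_K=\det a\,d\nu$. For a smooth boundary with outer normal $\nu$ and second fundamental form $\mathrm{II}$, we set
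\[
A=a(\nu)^{1/2}\,\mathrm{II}\,a(\nu)^{1/2},\qquad H=\tr A .
\]
On $\pa K$ we have $A=I$ and $H=n-1$.

A set $E$ is a \emph{$(\Lambda,r_0)$-minimizer} if $\Phi(E)\le\Phi(G)+\Lambda|E\Delta G|$ whenever $E\Delta G$ is compactly contained in a ball of radius $r_0$. We need the following facts for smooth elliptic $f$ \cite{SSA,Bom,DS,DPM}. The set $\Sigma=\pa^*E$ is a $C^{1,\alpha}$ hypersurface, relatively open in $\pa E$, and $\Hn(\pa E\setminus\Sigma)=0$. Blow-ups of $E$ are local minimizers of $\Phi$. A point of $\pa E$ belongs to $\Sigma$ if one of its blow-ups is a half-space.

If $g$ is smooth, a minimizer as in \eqref{mu} is a $(\Lambda,r_0)$-minimizer for some $\Lambda$ and $r_0$, the hypersurface $\Sigma$ is smooth, and
\begin{equation}\label{EL}
H=\mu-g\qquad\text{on }\Sigma .
\end{equation}
All of these facts will be used only qualitatively. The following consequence is known; compare \cite[Section 2]{DPG}.

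\begin{lemma}\label{lem:touch}
Let $f$ be smooth and elliptic, and let $E$ be a $(\Lambda,r_0)$-minimizer. A point of $\pa E$ at which there is an interior or an exterior tangent ball belongs to $\Sigma$.
\end{lemma}

\begin{proof}
Passing to the complement and to $f(-\,\cdot)$ if necessary, we may suppose that the ball is exterior. A blow-up $G$ is then a local minimizer with $0\in\pa G$ and, after a rotation, $G\subset\{x_n\le0\}$. Let $\Pi=\{x_n=0\}$.

We use the strong maximum principle in the following form. Suppose that a set in $\{x_n\le0\}$ cannot lower its energy by discarding a bounded piece. Then its support either contains $\Pi$ or is disjoint from $\Pi$. Indeed, otherwise Hopf's barrier gives a smooth graph with $H>0$ that cuts off a bounded piece, contradicting \eqref{calib}.

Thus $\Pi\subset\pa G$. Almost every point of $\Pi$ is regular, and near such a point $G$ coincides with $\{x_n\le0\}$. Consequently the local energy of $G$ is that of $\Pi$ plus the energy of $G'=\{x_n<0\}\setminus G$ for the surface tension $f(-\,\cdot)$. So the maximum principle applies to $G'$ as well. Its support does not contain $\Pi$, and hence does not meet $\Pi$. It follows that $G$ is a half-space near the origin. Hence some blow-up of $E$ is a half-space.
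\end{proof}

\section{The case of a smooth elliptic surface tension}\label{sec:smooth}

This section is devoted to the following estimate. Its constants do not depend on the ellipticity or smoothness of $f$, nor on $\Lambda$ and $r_0$.

\begin{proposition}\label{prop:smooth}
Let $f$ be smooth and elliptic, and assume \eqref{round}. Let $E$ be a compact $(\Lambda,r_0)$-minimizer with $\Sigma$ smooth and $|E|=|K|$. Suppose that $0<\e,\sigma\le c$ and that
\begin{gather}
|E\Delta K|\le\e,\qquad\Phi(E)\le\Phi(K)+\e,\qquad|H-(n-1)|\le\e\ \text{ on }\Sigma,\label{hyp1}\\
(1-\sigma)K\subset E\subset(1+\sigma)K.\label{hyp2}
\end{gather}
Then $(1-C\e)K\subset E\subset(1+C\e)K$. If in addition
\begin{equation}\label{hyp3}
|H(x)-H(y)|\le\e|x-y|\qquad\text{for all }x,y\in\Sigma,
\end{equation}
then $E$ is star-shaped with respect to every point of $(1-C\e)K$.
\end{proposition}

We assume \eqref{hyp1} and \eqref{hyp2} throughout the section. Define
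\[
\Sigma_+=\{x\in\Sigma:A(x)\ge0\},\qquad
\Sigma_0=\{x\in\Sigma:x\cdot\nu_E(x)=h_E(\nu_E(x))\}\subset\Sigma_+ .
\]
For $0<\eta<1$, define a set of exceptional normals by
\[
\cB_\eta=\nu_E(\Sigma_+\setminus\Sigma_0)\cup\{\nu\in S^{n-1}:|h_E(\nu)-f(\nu)|>\eta f(\nu)/2\}.
\]

\begin{lemma}\label{lem:gauss}
We have $S_K(\cB_\eta)\le C\e/\eta$.
\end{lemma}

\begin{proof}
Every linear function attains its maximum over $E$ at a point of $\Sigma_0$, by Lemma~\ref{lem:touch}. Hence $\nu_E(\Sigma_0)=S^{n-1}$. On $\Sigma_+$, the inequality of arithmetic and geometric means gives $0\le\det A\le1+C\e$. By the area formula,
\[
\Phi(K)=\int f\,dS_K\le\int_{\Sigma_0}f(\nu_E)\det A\,d\Hn\le(1+C\e)\int_{\Sigma_0}f(\nu_E)\,d\Hn .
\]
Together with \eqref{hyp1}, this gives $\Hn(\Sigma\setminus\Sigma_0)\le C\e$. The area formula then yields
\[
S_K\big(\nu_E(\Sigma_+\setminus\Sigma_0)\big)\le C\e .
\]
In the same way, since $\int_\Sigma x\cdot\nu_E\,d\Hn=n|E|=\Phi(K)$,
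\[
\int h_E\,dS_K\le(1+C\e)\int_{\Sigma_0}x\cdot\nu_E\,d\Hn\le\int f\,dS_K+C\e .
\]
On the other hand, the point $s\nabla f(\nu)$ belongs to $K\setminus E$ whenever $h_E(\nu)/f(\nu)<s\le1$. Integrating along these rays,
\[
\e\ge|K\setminus E|\ge\frac1n\int f\,\big(1-(h_E/f)^n\big)_+\,dS_K\ge\frac1n\int(f-h_E)_+\,dS_K .
\]
Thus $\int|h_E-f|\,dS_K\le C\e$, and Chebyshev's inequality finishes the proof.
\end{proof}

The next lemma is the measure estimate. We write $J$ for the tangential Jacobian.

\begin{lemma}\label{lem:abp}
Let $Z\subset C_0\eta K$ be a convex body with $\rho(Z)=\eta/(4n)$, and let $\cB\subset S^{n-1}$ be a Borel set. Let $\{\Xi_j\}$ be countably many smooth maps from open subsets of $S^{n-1}$ to $\R^n$. Suppose that each $\xi\in\pa Z$ has an outer unit normal $\nu$ such that
\begin{enumerate}
\item[(a)] $\xi=\Xi_j(\nu)$ and $J\Xi_j(\nu)\le C_0\eta^{n-1}\det a(\nu)$ for some $j$;
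\item[(b)] $\xi\cdot\nu\ge\eta f(\nu)/2$, unless $\nu\in\cB$.
\end{enumerate}
Then $S_K(\cB)\ge c$, where $c>0$ depends only on $n$, $R$, and $C_0$.
\end{lemma}

\begin{proof}
The normals at which $h_Z$ is not differentiable form a null set, and their images under the maps $\Xi_j$ are $\Hn$-null. Each remaining normal determines a single point $\xi=\nabla h_Z(\nu)$ of $\pa Z$. Let $\omega_j$ consist of those for which $j$ is the least index satisfying (a). The sets $\omega_j$ are disjoint, and the sets $\Xi_j(\omega_j)$ cover almost all of $\pa Z$. Almost every point of $\pa Z$ has only one normal. So, for every Borel set $\omega$, the area formula gives
\[
S_Z(\omega)\le\sum_j\int_{\omega\cap\omega_j}J\Xi_j\,d\nu\le C_0\eta^{n-1}S_K(\omega).
\]
By (b), we have $h_Z\ge\eta f/2$ at $S_Z$-almost every point outside $\cB$. Also $h_Z\ge-C\eta f$ everywhere. Using \eqref{inradius}, we obtain
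\[
\frac\eta2\,\Phi(Z)-C\eta\,S_Z(\cB)\le\int h_Z\,dS_Z=n|Z|\le\frac\eta4\,\Phi(Z).
\]
Therefore $S_Z(\cB)\ge c\,\Phi(Z)\ge c\,\eta^{n-1}$, and the conclusion follows.
\end{proof}

To apply this lemma, cover $\{x\in\Sigma:A(x)>0\}$ by countably many relatively open sets on which $\nu_E$ is a diffeomorphism. Denote the inverses by $Y_i$. If $Y_i(\nu)=x$, then
\begin{equation}\label{dY}
dY_i(\nu)=a(\nu)^{1/2}A(x)^{-1}a(\nu)^{1/2}.
\end{equation}
For $0<t\le\frac12$, set
\[
N_t=\{\zeta\in K:(1-t)E+t\zeta\subset E\},\qquad\eta(t)=1-\rho(N_t).
\]

\begin{lemma}\label{lem:gap}
There are $\eta_0>0$ and $C_1\ge1$, depending only on $n$ and $R$, with the following property. Suppose that either $t=\frac12$ or \eqref{hyp3} holds. If $\eta(t)\le\eta_0$, then $\eta(t)\le C_1\e$.
\end{lemma}

\begin{proof}
Write $\eta=\eta(t)$. We may assume that $\e\le\eta\le\eta_0$. Put
\[
s=1-\eta-\frac{\eta}{4n},\qquad Z_0=\{\xi:\xi+sK\subset N_t\}\subset(1-s)K .
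\]
The compact set $Z_0$ contains a translate of $\frac\eta{4n}K$, and no larger homothetic copy of $K$.

\medskip
\noindent\emph{Step 1: Contact points.}
Let $\xi\in\pa Z_0$. One possibility is that $\xi\in\pa((1-s)K)$. Then
\begin{equation}\label{type1}
\xi=(1-s)\nabla f(\nu)\qquad\text{for some }\nu\in S^{n-1}.
\end{equation}
Otherwise the compact set $(1-t)E+t(\xi+sK)\subset E$ must meet $\pa E$. Thus
\begin{equation}\label{type2}
x=(1-t)y+t(\xi+sz),\qquad x\in\pa E,\quad y\in E,\quad z\in K .
\end{equation}
The set $(1-t)y+t(\xi+sK)$ lies in $E$, so $z=\nabla f(\nu)$ for some $\nu$, and $E$ has an interior tangent ball at $x$. The interior of $(1-t)^{-1}(x-t\xi-tsK)$ is disjoint from $E$, because $x$ is not an interior point of $E$. So $E$ has an exterior tangent ball at $y$. By Lemma~\ref{lem:touch}, both $x$ and $y$ belong to $\Sigma$, and $\nu_E(x)=\nu_E(y)=\nu$.

\medskip
\noindent\emph{Step 2: Curvatures at the contact points.}
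Consider the case \eqref{type2}, and write $A=A(y)$ and $A'=A(x)$. For $p,q\in\nu^\perp$, move $y$ along $\pa E$ with velocity $a^{1/2}p$, and move $z$ along $\pa K$ with velocity $a^{1/2}q$. The corresponding point $(1-t)y+t(\xi+sz)$ remains in $E$. Comparing heights in the direction $\nu$ to second order, we find
\begin{equation}\label{second}
A'\big[(1-t)p+tsq\big]\le(1-t)A[p]+ts|q|^2,
\end{equation}
where $A[p]=Ap\cdot p$.

Let $M=(1-t)I+tsA$. The choice $q=-(1-t)p/(ts)$ shows that $M\ge0$. If $Mp=0$, equality holds in \eqref{second} for this choice. The difference of the two sides is a nonnegative quadratic form, so its derivative in $q$ vanishes there. This gives $q=0$, and hence $p=0$. Thus $M>0$. Taking $q=Ap$ in \eqref{second}, we now obtain $MA'M\le AM$, that is,
\[
A'\le G:=AM^{-1}.
\]

Let $\kappa_1,\dots,\kappa_{n-1}$ be the eigenvalues of $A$. We use the identity
\[
(1-t)\kappa+\frac ts-\frac{\kappa}{1-t+ts\kappa}=\frac{t(1-t)}{s}\,\frac{(1-s\kappa)^2}{1-t+ts\kappa}.
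\]
Summing over the eigenvalues gives
\begin{equation}\label{key}
\tr(G-A')+\frac{t(1-t)}s\sum_i\frac{(1-s\kappa_i)^2}{1-t+ts\kappa_i}
=H(y)-H(x)+t\Big(\frac{n-1}s-H(y)\Big).
\end{equation}
We have $|H(y)-H(x)|\le Ct\e$. For $t=\frac12$ this follows from \eqref{hyp1}; otherwise it follows from \eqref{hyp3} and $|x-y|\le Ct$. The right side of \eqref{key} is therefore at most $Ct\eta$. All terms on the left are nonnegative, and $t\le\frac12$. It follows that
\[
|1-s\kappa_i|\le C\sqrt\eta,\qquad 0\le G-A'\le Ct\eta\,I .
\]
If $\eta_0$ is small, then $A$, $A'$, and $G$ are all at least $\frac12I$. Since $G^{-1}=(1-t)A^{-1}+tsI$, we conclude that
\begin{equation}\label{jac}
\Big\|\frac{(A')^{-1}-(1-t)A^{-1}}t-sI\Big\|\le C\eta .
\end{equation}

\medskip
\noindent\emph{Step 3: Application of the measure estimate.}
In the case \eqref{type2}, the set $E$ lies below its tangent plane near $x$, because $A'>0$. For $\xi'\in Z_0$ we have $x+t(\xi'-\xi)\in E$. Hence $(\xi'-\xi)\cdot\nu\le0$ for all $\xi'\in Z_0$ near $\xi$. The same inequality holds in the case \eqref{type1}. By Tietze's theorem, each component of the interior of $Z_0$ is convex.

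Let $Z$ be the closure of a component for which $\rho(Z)=\eta/(4n)$. Then $\pa Z\subset\pa Z_0$, and the vector $\nu$ in Step 1 is an outer normal to $Z$ at $\xi$. We apply Lemma~\ref{lem:abp} with $\cB=\cB_\eta$ and with the maps
\[
(1-s)\nabla f,\qquad \frac{Y_i-(1-t)Y_j}{t}-s\nabla f .
\]
Condition (a) follows from \eqref{dY} and \eqref{jac}. Condition (b) is immediate in the case \eqref{type1}. In the case \eqref{type2}, both $x$ and $y$ belong to $\Sigma_+$. If $\nu\notin\cB_\eta$, they belong to $\Sigma_0$, so $x\cdot\nu=y\cdot\nu=h_E(\nu)$. Then
\[
\xi\cdot\nu=h_E(\nu)-sf(\nu)\ge\Big(1-\frac\eta2-s\Big)f(\nu)\ge\frac\eta2f(\nu).
\]
Lemmas~\ref{lem:abp} and~\ref{lem:gauss} now give $c\le S_K(\cB_\eta)\le C\e/\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
\emph{Step 1: The inner inclusion.}
By \eqref{hyp2}, $N_{1/2}\supset(1-3\sigma)K$. Lemma~\ref{lem:gap} thus gives $\eta(\frac12)\le C_1\e$.

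Whenever $\eta(t)\le C_1\e$, the set $N_t\subset K$ contains a translate $\xi+(1-C_1\e)K$. This forces $\xi\in C_1\e K$, and hence
\begin{equation}\label{Nt}
(1-C\e)K\subset N_t .
\end{equation}
If $\zeta\in N_{1/2}$, repeated application of the map $y\mapsto\frac12(y+\zeta)$ shows that $\zeta\in E$. Therefore $(1-C\e)K\subset E$.

\medskip
\noindent\emph{Step 2: Star-shapedness.}
Assume \eqref{hyp3}. The identity
\[
(1-t')y+t'\zeta=(1-t)y+t\Big(\zeta+\frac{t'-t}{t}(\zeta-y)\Big)
\]
shows that $\rho(N_{t'})\ge\rho(N_t)-C|t'-t|/t$. So $\eta$ is continuous on $(0,\frac12]$. By Lemma~\ref{lem:gap}, it takes no value in $(C_1\e,\eta_0]$, and this interval is nonempty when $\e$ is small. Step 1 then implies that $\eta(t)\le C_1\e$ for every $t\in(0,\frac12]$. Thus \eqref{Nt} holds for all these $t$. Composing homotheties with a fixed center, we obtain $(1-t)E+t\zeta\subset E$ for all $t\in[0,1]$ and $\zeta\in(1-C\e)K$.

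\medskip
\noindent\emph{Step 3: The outer inclusion.}
Let $\eta\in[0,\sigma]$ be the least number such that a translate of $E$ lies in $(1+\eta)K$. By Step 1, the translation vector has length at most $C(\eta+\e)$. It is therefore enough to prove that $\eta\le C\e$, and we may suppose that $\eta\ge\e$. Set
\[
s=1+\eta+\frac\eta{4n},\qquad Z=\{\xi:\xi+E\subset sK\}.
\]
Then $Z$ is a convex body, $\rho(Z)=\eta/(4n)$, and $Z\subset C\eta K$.

If $\xi\in\pa Z$, then $\xi+y=s\nabla f(\nu)$ for some $y\in\pa E$ and some $\nu$. By Lemma~\ref{lem:touch}, $y\in\Sigma_0$, with $\nu_E(y)=\nu$ and $A(y)\ge s^{-1}I$. The vector $\nu$ is an outer normal to $Z$ at $\xi$. Since $\tr A(y)\le n-1+\e$, we also have $A(y)\le(1+C\eta)I$. Thus $\|sI-A(y)^{-1}\|\le C\eta$, and the maps $s\nabla f-Y_i$ satisfy condition (a) of Lemma~\ref{lem:abp}. If $\nu\notin\cB_\eta$, then
\[
\xi\cdot\nu=sf(\nu)-h_E(\nu)\ge\frac\eta2f(\nu),
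\]
which is condition (b). Once more, $c\le S_K(\cB_\eta)\le C\e/\eta$.
\end{proof}

\section{Regularity for a general anisotropic surface energy}\label{sec:general}

We now remove the smoothness assumption on $f$ and prove Theorems~\ref{thm:lip} and~\ref{thm:haus}. Minimizers are not assumed to be unique, so the approximation has to select the given one.

\begin{proposition}\label{prop:general}
Let $f$ be any surface tension satisfying \eqref{round}, and let $0<\e\le c$. Suppose that $0\le g\le\e$ on $3K$. Let $E$ minimize $\En$ among subsets of $3K$ of volume $|K|$, and suppose that $|E\Delta K|\le\e$. Then
\[
(1-C\e)K\subset E\subset(1+C\e)K .
\]
If $g$ is also $\e$-Lipschitz on $3K$, then $E$ is star-shaped with respect to every point of $(1-C\e)K$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:density}, $E$ is compact. Choose a smooth function $\theta\ge0$ whose zero set is exactly $E$, scaled so that $\theta\le\e$ and $|\nabla\theta|\le\e$ on $3K$. Then $E$ is the unique minimizer in $3K$ for the potential $g+\theta$.

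Choose smooth elliptic surface tensions $f_k\to f$, with energies $\Phi_k$ and Wulff shapes $K_k$, such that $|K_k|=|K|$. Choose smooth functions $g_k\to g+\theta$ in $L^1(3K)$ with $0\le g_k\le2\e$. If $g$ is $\e$-Lipschitz, we take $g_k$ to be $2\e$-Lipschitz. Let $E_k$ minimize $G\mapsto\Phi_k(G)+\int_Gg_k$ among subsets of $3K$ of volume $|K|$. By compactness, lower semicontinuity, and uniqueness, $E_k\to E$ in $L^1$.

For large $k$, we have $|E_k\Delta K_k|\le2\e$. Comparison with $K_k$ gives $\Phi_k(E_k)\le\Phi_k(K_k)+C\e$. By Lemma~\ref{lem:density}, the inclusions \eqref{hyp2} hold for $E_k$ and $K_k$ with $\sigma=C\e^{1/n}$. In particular, $E_k$ stays away from $\pa(3K)$. Formula \eqref{mu} shows that its multiplier $\mu_k$ satisfies $|\mu_k-(n-1)|\le C\e$.

By \eqref{EL}, the hypotheses of Proposition~\ref{prop:smooth} hold with $C\e$ in place of $\e$ and $2R$ in place of $R$. This includes \eqref{hyp3} in the Lipschitz case. The resulting inclusions, including $(1-t)E_k+t\zeta\subset E_k$, pass to the $L^1$ limit after an increase of $C$.
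\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
We may assume that $L>0$, since otherwise $g=0$. Replace $E$ by $E/r$ and $g$ by $rg(r\,\cdot)$. Then $|E|=|K|$, and the function $\tilde g=\min\{g,\e/c\}$ satisfies
\[
|\tilde g(x)-\tilde g(y)|\le\e f_*(x-y).
\]
This property is preserved by linear changes of variables, and so are (i) and (ii). We may therefore assume \eqref{round}, in which case $\tilde g$ is $R\e$-Lipschitz.

Compare $E$ with a translate of $K$ centered at a point where $g\le\e$. If $c$ is small, we obtain $\En(E)\le\Phi(K)+C\e$. Hence
\[
\Phi(E)-\Phi(K)\le C\e,\qquad\int_Eg\le C\e .
\]
By \eqref{FMP}, after translating $E$ and $g$, we have $|E\Delta K|^2\le C(\Phi(E)-\Phi(K))$. In particular $|E\cap K|\ge|K|/2$, so $g\le C\e$ at some point of $K$. If $c$ is small, it follows that on $3K$ the function $g$ is $C\e$-Lipschitz and at most $C\e$. A second comparison gives
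\[
|E\Delta K|^2\le C\int_{K\setminus E}g\le C\e|E\Delta K| ,
\]
so that $|E\Delta K|\le C\e$. Lemma~\ref{lem:density}, with $\Omega=\R^n$, shows that $E\subset3K$. Proposition~\ref{prop:general} now gives (i) and (ii). Here we use the fact that a compact set which is star-shaped with respect to a ball has a Lipschitz radial function.

Return to the original variables. At a point $x$ where $\pa E$ is differentiable, (ii) implies $\nu_E\cdot(x-x_0)\ge(1-C\e)rf(\nu_E)$. By (i), $f_*(x-x_0)\le(1+C\e)r$. These two inequalities give the upper bound in (iii). The lower bound is the Fenchel inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:haus}]
The notion of $\e$-minimizer is invariant under linear changes of variables, so assume \eqref{round}. By \eqref{FMP}, after a translation,
\[
|E\Delta K|^2\le C\big(\Phi(E)-\Phi(K)\big)\le C\e|E\Delta K| .
\]
Moreover, $E$ solves \eqref{problem} for the potential $g=2\e\chi_{\R^n\setminus E}$. The conclusion follows from Lemma~\ref{lem:density} and Proposition~\ref{prop:general}.
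\end{proof}

\begin{example}\label{ex:box}
Let $K=[-1,1]^n$ and $g(x)=\max\{|x_1|,|x|-1\}$. By \cite[Corollary 1.2]{FZ}, minimizers of small mass are boxes. Their half-sides $a_i$ minimize $\sum_ia_i^{-1}+a_1/2$ subject to $\prod_ia_i=r^n$. Therefore
\[
a_1/a_2=1-a_1^2/2=1-r^2/2+o(r^2).
\]
For any choice of $x_0$, the error in (i) is at least of order $r^2$. The same is true of the oscillation in (iii), near one of the faces where facets orthogonal to $e_1$ and $e_2$ meet. Since $\e$ is comparable to $r^2$, neither rate can be improved.
\end{example}

\section{Loss of convexity in dimension $3$}\label{sec:nonconvex}

This section proves Theorem~\ref{thm:nonconvex}. We first construct nonconvex minimizers at one scale. Here $n=3$, and constants may depend on the polytope and on the function $\gamma$ chosen below.

Let $K$ be a polytope with facets $T_i$ and outer normals $\nu_i$. Let $\mathcal C(K)$ denote the polytopes of the form $\bigcap_i\{x\cdot\nu_i\le b_i\}$ that have volume $|K|$. We use the following result.

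\begin{theorem}[Figalli--Zhang {\cite[Theorem 1.4]{FZ}}]\label{thm:FZ}
There are $\sigma_K,c_K>0$ such that, if $|E|=|K|$ and $|E\Delta K|\le\sigma_K$, then
\[
\Phi(E)-\Phi(Q)\ge c_K|E\Delta Q|\qquad\text{for some }Q\in\mathcal C(K).
\]
\end{theorem}

\begin{lemma}\label{lem:data}
There is a dense set of $K\in\mathcal K$ such that $K$ is a polytope with triangular facets and the following holds. There is a bounded smooth function $\gamma(x)=\Gamma(|x|)$, with $\Gamma$ nondecreasing, zero near $0$, and constant near infinity, such that
\begin{enumerate}
\item[(a)] $\int_{K+\xi}\gamma>\int_K\gamma$ for every $\xi\ne0$;
\item[(b)] the averages of $\gamma$ over the facets $T_i$ are not all equal;
\item[(c)] $\nabla^2\gamma(v)[\nu_i\times\nu_j]<0$ whenever $v$ is a vertex of two distinct facets $T_i$ and $T_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Symmetric polytopes with triangular facets are dense in $\mathcal K$. After a generic linear map close to the identity, the facet planes are not all at the same distance from the origin, and $v\cdot(\nu_i\times\nu_j)\ne0$ for all the triples in (c). For a unit vector $\tau$,
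\[
\nabla^2\gamma(v)[\tau]=\Gamma''(|v|)\frac{(v\cdot\tau)^2}{|v|^2}+\frac{\Gamma'(|v|)}{|v|}\Big(1-\frac{(v\cdot\tau)^2}{|v|^2}\Big).
\]
Thus (c) holds if we choose $\Gamma'=1$, and $\Gamma''$ sufficiently negative, at each of the finitely many radii $|v|$.

Next take a smooth step function that rises from $0$ to $1$ just above the Euclidean inradius of $K$. Its average is less than $1$ on a nearest facet, and equals $1$ on a facet whose plane is farther away. Adding a suitable positive multiple of it to $\Gamma$ gives (b) and preserves (c).

Finally, $|B_s\cap(K+\xi)|\le|B_s\cap K|$ for every $s$, by symmetry and the Brunn--Minkowski inequality. If $\xi\ne0$, the inequality is strict for $s$ slightly larger than $\max_K|x|$, because $B_s$ then contains $K$ but not $K+\xi$. Since $\Gamma'>0$ near that radius, integration against $\Gamma'(s)\,ds$ gives (a).
\end{proof}

Fix such $K$ and $\gamma$, together with a smooth coercive function $g^1\ge0$ that vanishes on $2K$. Consider the problem
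\begin{equation}\label{Ped}
\min\Big\{\Phi(E)+\delta P(E)+\int_Eg\ :\ |E|=|K|\Big\},\qquad g=g^1+\e\gamma ,
\end{equation}
where $P$ is the Euclidean perimeter. The surface energy $\Phi+\delta P$ has Wulff shape $K+\delta B$.

\begin{proposition}\label{prop:nonconvex}
For every sufficiently small $\e>0$, there is $\delta_0>0$ such that no minimizer of \eqref{Ped} is convex when $0<\delta<\delta_0$.
\end{proposition}

We first show that minimizers are very close to polytopes, and then that these polytopes have a new edge.

\begin{lemma}\label{lem:close}
Let $\e$ be small and $0\le\delta\le\e^2$. For every minimizer $E$ of \eqref{Ped}, there is $Q\in\mathcal C(K)$ with
\[
|E\Delta Q|\le C\delta^2 .
\]
Moreover, $Q\to K$ in the Hausdorff distance as $\e\to0$, uniformly in $\delta$ and $E$.
\end{lemma}

\begin{proof}
Comparison with $K$ and the Wulff inequality give
\[
\Phi(E)-\Phi(K)+\int_Eg^1\le C\e,\qquad\int_E\gamma\le\int_K\gamma+C\e .
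\]
By \eqref{FMP} and the coercivity of $g^1$, any sequence of minimizers with $\e\to0$ has a subsequence that converges in $L^1$ to some $K+\xi$. Lemma~\ref{lem:data}(a) forces $\xi=0$.

Let $Q$ be given by Theorem~\ref{thm:FZ}. Since $\Phi(Q)\ge\Phi(K)$, we have $|E\Delta Q|\le C\e$. Thus $Q\to K$ in $L^1$, and by convexity also in the Hausdorff distance. In particular $Q\subset2K$ for small $\e$. Using $Q$ as a competitor gives
\begin{equation}\label{compareQ}
c_K|E\Delta Q|\le\delta\big(P(Q)-P(E)\big)+C\e|E\Delta Q| .
\end{equation}

Write $Q=\bigcap_i\{x\cdot\nu_i\le b_i\}$. Let $X$ be the gradient of a mollification, at a small scale $s$, of the function $\max_i(x\cdot\nu_i-b_i)$. Then $|X|\le1$ and $|\DIV X|\le C/s$. Also $X=\nu_Q$ on $\pa Q$, outside a set of area at most $Cs$. Hence
\[
P(E)\ge\int_E\DIV X\ge P(Q)-Cs-\frac Cs|E\Delta Q| .
\]
Optimizing in $s$ gives $P(Q)-P(E)\le C|E\Delta Q|^{1/2}$. Substitute this in \eqref{compareQ} and absorb the last term.
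\end{proof}

\begin{lemma}\label{lem:edge}
Let $\e$ be small and $\delta=0$. Every minimizer of \eqref{Ped} is a polytope $Q\in\mathcal C(K)$ with an edge $e$ that has the following properties.
\begin{enumerate}
\item[(a)] The two facets along $e$ have normals $\nu_i$ and $\nu_j$, where $T_i\cap T_j$ is a single vertex $v$ of $K$.
\item[(b)] If $\mu$ is the multiplier \eqref{mu} of $Q$, then $1/(\mu-g)$ is positive and strictly concave along $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:close}, the minimizer is a polytope $Q\in\mathcal C(K)$ close to $K$. Every facet and every edge of $K$ therefore has a counterpart in $Q$.

Suppose that $Q$ has no other edges. Then each facet of $Q$ is a triangle homothetic to the corresponding $T_i$, and adjacent facets have the same ratio of homothety. Since $|Q|=|K|$, it follows that $Q=K+\xi$, with $\xi$ small. Move the $i$th facet outward by $s$, to obtain a polytope $Q_s$ whose $i$th facet has area $\alpha_i(s)$. Then
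\[
\Phi(Q_s)=3|Q_s|-s\alpha_i(s),\qquad|Q_s|=|K|+s\alpha_i(0)+o(s).
\]
Applying \eqref{lagrange} with both signs of $s$, we find that the average of $g$ over $T_i+\xi$ is $\mu-2$ for every $i$. For small $\xi$, this contradicts Lemma~\ref{lem:data}(b).

Thus $Q$ has an edge $e$ between two facets whose counterparts $T_i$ and $T_j$ share no edge. As $Q$ is close to $K$, these two facets of $K$ do meet, necessarily in a single vertex $v$, and $e$ is close to $v$. This proves (a).

By \eqref{mu}, $\mu=2+O(\e)$. Differentiating in the direction $\nu_i\times\nu_j$ of $e$, we get
\[
\Big(\frac1{\mu-\e\gamma}\Big)''=\frac{\e\gamma''}{(\mu-\e\gamma)^2}+\frac{2\e^2(\gamma')^2}{(\mu-\e\gamma)^3}.
\]
For small $\e$, this is negative along $e$ by Lemma~\ref{lem:data}(c).
\end{proof}

We will twice use the following compactness fact. Suppose that a sequence of Wulff shapes converges to a convex body, and that a sequence of continuous potentials converges locally uniformly and has a common coercive lower bound. Then any corresponding sequence of convex minimizers of a fixed mass has a subsequence that converges, in the Hausdorff distance, to a convex minimizer of the limit problem. Indeed, convex bodies of fixed volume and bounded surface area have bounded diameter, and coercivity bounds their position. The energy is continuous along the convergent subsequence, and it suffices to test the limit against bounded competitors.

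\begin{proof}[Proof of Proposition~\ref{prop:nonconvex}]
Fix a small $\e$, and suppose that there are convex minimizers $E_\delta$ along a sequence $\delta\to0$. Passing to a subsequence, $E_\delta$ converges to a minimizer $Q$ for $\delta=0$. The multipliers $\mu_\delta$ of $E_\delta$ converge to the multiplier $\mu$ of $Q$. Let $e,\nu_i,\nu_j,v$ be as in Lemma~\ref{lem:edge}. Let $Q_\delta\to Q$ be the polytopes associated with $E_\delta$ by Lemma~\ref{lem:close}.

\medskip
\noindent\emph{Step 1: Blow-up across the edge.}
Choose orthonormal coordinates with $e_1$ parallel to $e$, and with $\nu_i,\nu_j$ proportional to $(0,\pm p,1)$, where $p>0$. Place the origin on the corresponding edge of $Q_\delta$, at a point that converges to the midpoint $o$ of $e$. In a fixed small box over the square $(-l,l)^2$, we then have
\[
Q_\delta=\{x_3\le-p|x_2|\},\qquad E_\delta=\{x_3\le u_\delta(x_1,x_2)\},
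\]
where $u_\delta$ is concave. Set $U_\delta(y,s)=\delta^{-1}u_\delta(y,\delta s)$. By Lemma~\ref{lem:close},
\[
\int_{-l}^l\int_{-l/\delta}^{l/\delta}\big|U_\delta(y,s)+p|s|\big|\,ds\,dy\le C .
\]
Concave functions that are locally bounded in $L^1$ are locally precompact in the uniform norm. So a subsequence of $U_\delta$ converges locally uniformly to a concave function $U$ on $(-l,l)\times\R$, and
\begin{equation}\label{L1}
\int_{-l}^l\int_\R\big|U(y,s)+p|s|\big|\,ds\,dy<\infty .
\end{equation}
Put $\kappa(y)=\mu-g(o+ye_1)$.

\medskip
\noindent\emph{Step 2: The equation on each slice.}
For a smooth function $\phi$ of one variable, write $k[\phi]=-\phi''(1+\phi'^2)^{-3/2}$. We claim that, if $|\phi'(s_0)|<p$, then
\begin{equation}\label{visc}
\begin{aligned}
k[\phi](s_0)&\le\kappa(y_0)&&\text{if $U(y_0,\cdot)-\phi$ has a local maximum at $s_0$},\\
k[\phi](s_0)&\ge\kappa(y_0)&&\text{if $U(y_0,\cdot)-\phi$ has a local minimum at $s_0$}.
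\end{aligned}
\end{equation}

Suppose that the first assertion fails. Adding a constant and $(s-s_0)^4$ to $\phi$, we may assume that the maximum is strict and equal to zero. Choose a small closed rectangle $I\times J$ centered at $(y_0,s_0)$, and a number $\beta>0$, such that
\[
|\phi'(s)|<p,\qquad k[\phi](s)\ge\kappa(y)+2\beta\qquad\text{on }I\times J,
\]
and $U(y,s)<\phi(s)$ on $I\times\pa J$. For $M$ large, the function $\psi(y,s)=\phi(s)+M(y-y_0)^2$ exceeds $U$ on the whole boundary of the rectangle. Hence, for small $\delta$, the maximum $b_\delta$ of $U_\delta-\psi$ over $I\times J$ is attained only in the interior.

Fix such a $\delta$. For small $\tau>0$, consider the graph
\[
x_3=\delta\big(\psi(x_1,x_2/\delta)+b_\delta-\tau\big),\qquad(x_1,x_2/\delta)\in I\times J .
\]
It cuts off from $E_\delta$ a piece $V_\tau$ of positive volume, away from the boundary of the rectangle, and $|V_\tau|\to0$ as $\tau\to0$.

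Every direction in the open arc between $\nu_i$ and $\nu_j$ exposes exactly the face $T_i\cap T_j=\{v\}$ of $K$. Thus $f(\nu)=v\cdot\nu$ in a neighborhood of this open arc. For small $\delta$, the upward normal $\nu$ of the graph lies in that neighborhood. Extend $\nu$ to be independent of $x_3$. Then $X=v+\delta\nu$ takes values in $K+\delta B$ and calibrates the graph for the energy $\Phi+\delta P$. As $\delta\to0$,
\[
\DIV X=-\pa_s\frac{\psi_s}{W}-\delta^2\pa_y\frac{\psi_y}{W}\longrightarrow k[\phi],\qquad W=\big(1+\psi_s^2+\delta^2\psi_y^2\big)^{1/2},
\]
uniformly on $I\times J$. So we may assume that $\DIV X\ge\mu_\delta-g+\beta$ on $V_\tau$. Write $\En_\delta$ for the energy in \eqref{Ped}. By \eqref{calib},
\[
\En_\delta(E_\delta\setminus V_\tau)-\En_\delta(E_\delta)\le-(\mu_\delta+\beta)|V_\tau| .
\]
By \eqref{calib} and lower semicontinuity, the surface energy of $E_\delta\setminus V_\tau$ converges to that of $E_\delta$ as $\tau\to0$. Hence \eqref{lagrange} applies, and it contradicts the last inequality.

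The second assertion in \eqref{visc} is proved in the same way. One touches from below, adds the piece between the two graphs to $E_\delta$, and uses the second inequality in \eqref{calib}.

\medskip
\noindent\emph{Step 3: Identification of the slices.}
By \eqref{L1}, for almost every $y$ the function $w=U(y,\cdot)$ satisfies $w+p|\cdot|\in L^1(\R)$. Fix such a $y$. On each half-line, $w+p|\cdot|$ is concave. It is therefore nonpositive, nondecreasing in $|s|$, and tends to zero at infinity.

For $r>0$, consider the wedge rounded by a circle of radius $r$:
\[
\Psi_r(s)=\begin{cases}\sqrt{r^2-s^2}-r\sqrt{1+p^2},&|s|<rp/\sqrt{1+p^2},\\ -p|s|,&\text{otherwise}.\end{cases}
\]
This is a $C^1$ function. On the open circular arc, $|\Psi_r'|<p$ and $k[\Psi_r]=1/r$. Also $w-\Psi_r\to0$ at infinity.

If $w-\Psi_r$ has a positive maximum, it is attained on the open arc, because $w\le-p|\cdot|$. Then \eqref{visc} gives $1/r\le\kappa(y)$.

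Suppose instead that $w-\Psi_r$ has a negative minimum at $s_0$. The concave function $w$ is then differentiable at $s_0$, with $w'(s_0)=\Psi_r'(s_0)$. If $s_0$ were outside the open arc, then $w+p|\cdot|$ would have zero derivative at $s_0$. It would be constant from $s_0$ outward, and hence zero there, contradicting $w(s_0)<\Psi_r(s_0)$. So $s_0$ lies on the open arc, and \eqref{visc} gives $1/r\ge\kappa(y)$.

We conclude that $w\le\Psi_r$ for $r<1/\kappa(y)$, and $w\ge\Psi_r$ for $r>1/\kappa(y)$. Thus $w=\Psi_{1/\kappa(y)}$. By continuity,
\[
U(y,0)=-\frac{\sqrt{1+p^2}-1}{\kappa(y)}\qquad\text{for all }y\in(-l,l).
\]
The left side is concave in $y$, whereas the right side is strictly convex by Lemma~\ref{lem:edge}(b). This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonconvex}]
Let $\mathcal U_j$ be the set of pairs $(K,g)\in\mathcal K\times\mathcal G$ for which there is a mass $m<1/j$ with no convex minimizer. The compactness fact above shows that $\mathcal U_j$ is open. We prove that it is dense.

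Functions vanishing near the origin are dense in $\mathcal G$. Indeed, we may multiply any $g\in\mathcal G$ by radially nondecreasing cutoffs that vanish near the origin and equal $1$ outside shrinking balls. The products converge to $g$ in $\mathcal G$, because $g$ vanishes to infinite order at the origin. It therefore suffices to approximate pairs $(K,g^0)$ in which $K$ is as in Lemma~\ref{lem:data} and $g^0$ vanishes near the origin.

Fix $r>0$ so small that $g^0=0$ on $2rK$ and $m=|rK|<1/j$. Define
\[
g_\e(x)=g^0(x)+\frac\e r\,\gamma\Big(\frac xr\Big).
\]
Then $g_\e\in\mathcal G$, and $g_\e\to g^0$ in $\mathcal G$ as $\e\to0$. After rescaling by $r$, problem \eqref{problem} with data $(K+\delta B,g_\e,m)$ becomes \eqref{Ped} with $g^1=rg^0(r\,\cdot)$. By Proposition~\ref{prop:nonconvex}, we have $(K+\delta B,g_\e)\in\mathcal U_j$ if first $\e$ and then $\delta$ are chosen small. Hence $\mathcal U_j$ is dense, and Baire's theorem shows that $\bigcap_j\mathcal U_j$ is a dense $G_\delta$ set.

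For the last assertion, recall that strictly convex $C^1$ bodies form a $G_\delta$ set \cite{Kle}, and that they are dense in $\mathcal K$. The functions that are strictly increasing in $|x|$ likewise form a dense $G_\delta$ subset of $\mathcal G$. The intersection of the product of these two sets with $\bigcap_j\mathcal U_j$ is still dense.
\end{proof}

\end{document}
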